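\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\bf Proof:\ }}{\hfill$\Box$\medskip}
\newcommand{\npf}{\hfill$\Box$\medskip}
\def\R{{\mathbb R}}

\begin{document}

\title{Finding largest convex polygons in planar point sets in truly sub-cubic time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a set $P$ of $n$ points in general position in the plane, the MAX CONVEX SUBSET problem asks for a largest subset of $P$ in convex position. The MAX EMPTY CONVEX SUBSET problem requires, in addition, that no point of $P$ lie inside the resulting polygon. Algorithms running in $O(n^3)$ time have been known for these problems since 1980 and 1985, respectively. We give deterministic $O(n^{7/3}\log^4 n)$ time algorithms for both. If the optimal polygon has $k$ vertices, the running time is also $O(kn^2\log^4 n)$.

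Our starting point is the dominance method that Vassilevska, Williams and Yuster used for finding heaviest triangles. Extending convex paths by one edge is a dominance computation, and we show that it takes near-linear time per starting point. To deal with long paths, we prove that every family of polynomially many convex paths with $\ell\ge n^{1/3}$ vertices can be hit by $O((n/\ell)^{3/2}\log n)$ pairs, each consisting of a point and a tangent direction.
\end{abstract}

\section{Introduction}

Erd\H{o}s and Szekeres \cite{ES35} proved that every sufficiently large planar point set in general position contains $k$ points in convex position. Finding a largest such subset of a {\em given} set is a classical problem of computational geometry. Chv\'atal and Klincsek \cite{CK80} solved it in $O(n^3)$ time in 1980, and Edelsbrunner and Guibas \cite{EG89} obtained the same running time with linear space. In three dimensions the problem is already NP-hard \cite{KW11}.

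In this paper we lower the exponent of the planar problem from $3$ to $7/3$. Throughout, $P$ is a set of $n\ge3$ points in {\em general position}, meaning that no three are collinear. After a shear we may assume that their $x$-coordinates are distinct. A {\em polygon} is always a convex polygon whose vertices belong to $P$, and its {\em size} is its number of vertices. We work in the real RAM, with comparisons and the four arithmetic operations. All of our algorithms are deterministic.

\begin{theorem}\label{t-convex}
A largest subset of $P$ in convex position can be found in
$$O(n^2\min\{k,n^{1/3}\}\log^4 n)\le O(n^{7/3}\log^4 n)$$
time, where $k$ is the size of this subset.
\end{theorem}

The earlier algorithms try each point as an extreme vertex of the polygon, and run a quadratic dynamic program for each choice. A longest $x$-monotone convex path can be found in $O(n^2)$ time \cite{EG89}, so the third factor of $n$ is the cost of closing the path. To our knowledge, no $O(n^{3-\varepsilon})$ bound with $\varepsilon>0$ has been published for MAX CONVEX SUBSET.

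A polygon is {\em empty} if its interior contains no point of $P$. Avis and Rappaport \cite{AR85} found a largest empty polygon in $O(n^3)$ time (see also \cite{EG89}). The algorithm of Dobkin, Edelsbrunner and Overmars \cite{DEO90} takes time proportional to the number of empty triangles. This number is quadratic in expectation for uniformly random points in a square, but it is cubic in the worst case. Our method handles emptiness at no extra cost.

\begin{theorem}\label{t-empty}
A largest empty polygon of $P$ can be found in
$$O(n^2\min\{k,n^{1/3}\}\log^4 n)\le O(n^{7/3}\log^4 n)$$
time, where $k$ is the size of this polygon.
\end{theorem}

The proofs have two ingredients. The first is the dominance method of Vassilevska, Williams and Yuster \cite{VWY06}. They express a condition on three vertices as a comparison $A[p,u]<B[u,v]$ between entries of two matrices. They then process all such comparisons together by splitting the entries according to rank, following Matou\v{s}ek \cite{Ma91}. They also show that an optimal solution can be read from an extreme witness of a matrix product.

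Convexity has the same form. Let $A[p,u]$ be the earliest direction in which a left-turning path from $p$ with $j$ edges can arrive at $u$, and let $B[u,v]$ be the direction from $u$ to $v$. Some such path can be continued to $v$ exactly when $A[p,u]<B[u,v]$. Among these witnesses $u$, only the one minimizing $B[u,v]$ needs to be kept. For arbitrary matrices, this product can be computed in $O(n^{(3+\omega)/2})$ time \cite{DP09}, where $\omega$ is the matrix multiplication exponent. We show that when $B$ is a matrix of slopes, the comparisons between different rank classes can be resolved with convex hulls, and each row of the product takes only $O(n\log^3n)$ time. As a result, our algorithms use neither fast matrix multiplication nor the recent sub-cubic distance product of \cite{AV26}.

This gives an $O(kn^2\log^3n)$ time algorithm, which is still cubic for large $k$. The second ingredient reduces the number of starting points as the paths grow. Treating short paths by products and long paths by a hitting set is a familiar plan in graph algorithms \cite{Ki99,Zw02}, and the closest precedent is Vassilevska's work on nondecreasing paths \cite{Va08}. For polygons, however, hitting a vertex does not suffice. To close the path convexly we also need a supporting line at that vertex. There are $\Theta(n^2)$ choices of a point and a line through it, and a path with $\ell$ vertices may be supported by only $O(\ell)$ of them. The usual counting argument therefore gives a hitting set of size about $n^2/\ell$, which is no better than the $n$ starting points we had. We obtain size $O((n/\ell)^{3/2}\log n)$ for $\ell\ge n^{1/3}$ by adapting the argument with which Dey \cite{De98} bounded the number of planar $k$-sets.

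Section 2 presents the dominance computation, and Section 3 constructs the hitting sets. Theorems \ref{t-convex} and \ref{t-empty} are proved in Section 4. We close with some remarks and open problems.

\section{Dominance computations with slopes}

In this section $Q$ is a set of $m$ points in general position, with distinct $x$-coordinates. We write $\sigma(u,v)$ for the slope of the line through $u$ and $v$. Each $u\in Q$ has a {\em threshold} $t(u)\in\R\cup\{-\infty,+\infty\}$.

\begin{definition}
A point $u$ is a {\em witness} for $v$ if $x(u)<x(v)$ and $t(u)<\sigma(u,v)$. The {\em minimum witness} for $v$ is the witness with the smallest $\sigma(u,v)$. A segment $uv$ is {\em clear} if every $q\in Q$ with $x(u)<x(q)<x(v)$ lies below it.
\end{definition}

\begin{theorem}\label{t-dom}
The minimum witnesses of all points of $Q$ (where they exist) can be found in $O(m\log^3m)$ time. The same holds if $u$ counts as a witness for $v$ only when $uv$ is clear.
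\end{theorem}

We use one standard data structure \cite{Pr79}. The convex hull of at most $m$ points can be maintained under insertions in $O(\log m)$ time per insertion. The extreme point in a given direction, and the tangents from a given exterior point, can then be found in $O(\log m)$ time. By duality, the lower envelope of a set of lines can be maintained under insertions, and evaluated at a given abscissa, within the same bounds.

We first treat two sets separated by a vertical line.

\begin{lemma}\label{l-sep}
Let $U,V\subseteq Q$, with every point of $U$ to the left of every point of $V$. In $O(m\log^2m)$ time we can find, for every $v\in V$, its minimum witness among the points of $U$.
\end{lemma}
\begin{proof}
Discard the points of $U$ with threshold $+\infty$. Replace the thresholds $-\infty$ by a number smaller than all slopes (the smallest slope is attained by two points that are consecutive in $x$-order). Let $\lambda_u$ be the line through $u$ with slope $t(u)$. Then $u\in U$ is a witness for $v\in V$ if and only if $v$ is strictly above $\lambda_u$.

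The case $|U|\le1$ is immediate. Otherwise, sort $U$ by threshold and split it into a lower half $U_1$ and an upper half $U_2$. Let $\tau$ be the largest threshold in $U_1$, and put $h(q)=y(q)-\tau x(q)$. For $u\in U$ and $v\in V$,
\begin{equation}\label{e-h}
\sigma(u,v)\le\tau\iff h(u)\ge h(v).
\end{equation}
Let $V_1$ consist of the points $v\in V$ that have a witness $u\in U_1$ with $\sigma(u,v)\le\tau$, and let $V_2=V\setminus V_1$. To compute $V_1$, scan $U_1\cup V$ by decreasing $h$, taking points of $U_1$ first in case of ties. Maintain the lower envelope of the lines $\lambda_u$ of the scanned points of $U_1$. By (\ref{e-h}), a point $v$ belongs to $V_1$ if and only if it is strictly above the envelope when it is scanned.

Suppose that $v\in V_1$. Every witness $u\in U_2$ for $v$ has $\sigma(u,v)>t(u)\ge\tau$. Hence the minimum witness for $v$ lies in $U_1$, and it is found by a recursive call on $(U_1,V_1)$.

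Suppose that $v\in V_2$. Its witnesses in $U_1$ are exactly the points $u\in U_1$ with $h(u)<h(v)$. Indeed, these points satisfy $\sigma(u,v)>\tau\ge t(u)$, and the other points of $U_1$ are excluded by the definition of $V_2$. Scan $U_1\cup V_2$ by increasing $h$, taking points of $V_2$ first in case of ties, and maintain the convex hull of the scanned points of $U_1$. Since $v$ is to the right of this hull, the upper tangent from $v$ gives its minimum witness in $U_1$. A recursive call on $(U_2,V_2)$ gives its minimum witness in $U_2$, and we keep the better of the two.

Both $U$ and $V$ are partitioned between the two calls. Each level of the recursion therefore takes $O(m\log m)$ time, and there are $O(\log m)$ levels.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t-dom}:}\,
Split $Q$ by $x$-coordinate into a left half $U$ and a right half $V$. Solve the problem in each half recursively, apply Lemma \ref{l-sep} to $(U,V)$, and keep the better witness for each point of $V$. The total time is $O(m\log^3m)$.

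Now suppose that segments must be clear. A segment within one half is clear in that half if and only if it is clear in $Q$, so the recursive calls remain valid. For $u\in U$ and $v\in V$, put
$$
\alpha(u)=\max_{q\in U,\ x(q)>x(u)}\sigma(u,q),\qquad
\beta(v)=\min_{q\in V,\ x(q)<x(v)}\sigma(q,v),
$$
where an empty maximum is $-\infty$ and an empty minimum is $+\infty$. Inserting $U$ into a convex hull from right to left, and $V$ into another from left to right, gives all these values by tangent queries in $O(m\log m)$ time.

A point $q$ with $x(u)<x(q)<x(v)$ is below $uv$ if and only if $\sigma(u,q)<\sigma(u,v)$, or equivalently $\sigma(u,v)<\sigma(q,v)$. Hence $uv$ is clear if and only if
$$\alpha(u)<\sigma(u,v)<\beta(v).$$
Apply Lemma \ref{l-sep} with the thresholds $\max\{t(u),\alpha(u)\}$. If the witness returned for $v$ has slope less than $\beta(v)$, it is the required witness in $U$. Otherwise no witness in $U$ is joined to $v$ by a clear segment. \npf

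\section{Hitting long convex chains}

A {\em chain} is a sequence of distinct consecutive vertices of a polygon. Its vertices other than the first and the last are its {\em corners}, and an edge joining two corners is an {\em inner edge}. A {\em cup} is a sequence of points with increasing $x$-coordinates whose edges have increasing slopes. A {\em cap} is defined in the same way, with decreasing slopes.

\begin{definition}
An {\em anchor} is a pair $(p,H)$, where $p\in P$ and $H$ is an open half-plane whose boundary contains $p$ and no other point of $P$. The anchor {\em pins} a chain if $p$ is a corner of the chain and both neighbors of $p$ in the chain lie in $H$.
\end{definition}

As $H$ rotates about $p$, its boundary passes through another point of $P$ exactly $2(n-1)$ times, and $P\cap H$ does not change between these events. We keep one anchor from each of the $2(n-1)$ resulting arcs, so there are fewer than $2n^2$ anchors in all.

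\begin{theorem}\label{t-hit}
Let $\max\{14,n^{1/3}\}\le\ell\le n$, and let $\cal F$ be a multiset of $M\le n^{O(1)}$ chains, each with $\ell$ vertices. In $O((n^2+M\ell)\log n)$ time we can find a set of $O((n/\ell)^{3/2}\log n)$ anchors such that every chain of $\cal F$ is pinned by one of them.
\end{theorem}

We shall show that some anchor pins many chains, and then choose anchors greedily. As in \cite{De98}, we estimate the number of crossings between chains in two ways, and the upper bound comes from charging crossings to common tangents. Our chains may share vertices and edges, so we give the argument in full.

Two segments {\em cross} if they meet in a single point that is interior to both. A line {\em touches} a cup if it passes through two points of $P$, at least one of which is a corner of the cup, and no vertex of the cup lies below it.

\begin{lemma}\label{l-cross}
Let $C$ and $D$ be cups in $P$, and suppose that $g$ lines touch both. Then at most $2g+4$ pairs consisting of an edge of $C$ and an edge of $D$ cross.
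\end{lemma}
\begin{proof}
By symmetry, it suffices to bound by $g+2$ the number of crossings in which the edge of $C$ has the smaller slope. Associate with such a crossing the interval $[s,s']$, where $s<s'$ are the slopes of its two edges.

These intervals are pairwise disjoint. To see this, regard the cups as graphs of convex functions $f_C$ and $f_D$. Consider two such crossings, at abscissas $x_1<x_2$, with intervals $[s_1,s_1']$ and $[s_2,s_2']$. We have $f_C<f_D$ just after $x_1$, and $f_C>f_D$ just before $x_2$. Thus $f_C'(z)>f_D'(z)$ for some $z\in(x_1,x_2)$, and convexity gives
$$s_2\ge f_C'(z)>f_D'(z)\ge s_1'.$$

Discard the at most two crossings whose interval contains the last slope of $C$ or the first slope of $D$. Let $[s,s']$ be the interval of a remaining crossing. Every $\tau\in(s,s')$ lies strictly between the first and the last slope of $C$, and likewise for $D$. Define
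$$\phi_C(\tau)=\min_{q\in C}\,(y(q)-\tau x(q)),$$
and define $\phi_D$ similarly. For $\tau\in(s,s')$, both minima are attained only at corners.

The line through the crossing edge of $C$ supports $C$ from below, and $D$ passes below this line. Hence $\phi_C(s)>\phi_D(s)$. In the same way, $\phi_C(s')<\phi_D(s')$. By continuity there is a smallest $\tau\in(s,s')$ with $\phi_C(\tau)=\phi_D(\tau)$. The line $y=\tau x+\phi_C(\tau)$ supports both cups from below and contains a corner of each. If it contained only one point of $P$, that point would be the unique minimizer for both cups. Then $\phi_C$ and $\phi_D$ would agree in a neighborhood of $\tau$, contrary to the choice of $\tau$. So the line touches both cups. Since the intervals are disjoint, different crossings give different lines.
\end{proof}

The lower bound uses the crossing lemma \cite{ACNS82,Le83}: a straight-line drawing of a simple graph on $P$ with $e\ge4n$ edges has at least $e^3/(64n^2)$ crossing pairs of edges (see \cite{AZ} for this constant). Thus, for every $e\ge0$, it has at least $e^3/(64n^2)-n$ crossing pairs. We deal with repeated edges by sampling, in the manner of Sz\'ekely \cite{Sz97}.

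\begin{lemma}\label{l-popular}
Consider a multiset of $M\ge1$ cups in $P$, each with at least $r\ge1$ inner edges. Let $\Delta$ be the largest number of these cups pinned by a single anchor. Then
$$
\frac{M}{\Delta}\le\max\left\{\frac{256\,n^2}{r^3}\,,\ 34\left(\frac nr\right)^{3/2}\right\}.
$$
\end{lemma}
\begin{proof}
We need three counts.

First, {\em a segment $uv$ is an inner edge of at most $\Delta$ cups}. Rotate the line $uv$ slightly about $u$, so that $v$ is above it. Together with $u$, the upper half-plane forms an anchor that pins every cup having $uv$ as an inner edge. In particular, $\Delta\ge1$.

Second, {\em a line $L$ touches at most $4\Delta$ cups}. Let $p$ be one of the two points of $P$ on $L$, and consider a touched cup with a corner at $p$. The two neighbors of $p$ lie on or above $L$, and at most one lies on $L$. So the cup is pinned by one of the two anchors obtained by rotating the upper half-plane of $L$ slightly about $p$. Four anchors therefore account for all the touched cups.

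Third, {\em a cup is touched by at most $2n$ lines}. A touching line supports the convex hull of the cup. Either it contains an edge of the cup, or it passes through a point of $P$ outside this hull. Each such point lies on only two supporting lines.

By the second and third counts, there are at most $\frac12\cdot M\cdot2n\cdot4\Delta=4Mn\Delta$ ways to choose an unordered pair of cups and a line touching both. Let $X$ be the number of crossing pairs of edges, summed over all unordered pairs of cups. Lemma \ref{l-cross} gives
\begin{equation}\label{e-upper}
X\le2M^2+8Mn\Delta.
\end{equation}

For a segment $uv$, let $\mu(uv)\le\Delta$ be the number of cups in which it is an inner edge. Form a simple graph on $P$ by keeping each segment $uv$ independently with probability $\mu(uv)/\Delta$. Put $\rho=M/\Delta\ge1$. The expected number of edges is at least $\rho r$. Two edges of the same cup never cross, so the expected number of crossing pairs is at most $X/\Delta^2$. The crossing lemma, Jensen's inequality and (\ref{e-upper}) now give
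$$
\frac{(\rho r)^3}{64n^2}\le\frac{X}{\Delta^2}+n\le2\rho^2+9n\rho\le\max\{4\rho^2,\,18n\rho\}.
$$
Hence $\rho\le256n^2/r^3$ or $\rho^2\le1152\,(n/r)^3$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t-hit}:}\,
A chain reverses its horizontal direction at most twice. It therefore splits into at most three pieces, each of which is a cup or a cap when read from left to right. Replace each chain by its longest piece. This piece has at least $(\ell-1)/3-2\ge\ell/6$ inner edges, and an anchor that pins it also pins the chain. We describe the treatment of the cups. The caps are treated in the same way after a reflection.

Repeatedly choose an anchor that pins the largest number of remaining cups, and remove these cups. Since $\ell\ge n^{1/3}$, we have $n^2/\ell^3\le(n/\ell)^{3/2}$. By Lemma \ref{l-popular}, each step removes an $\Omega((\ell/n)^{3/2})$ fraction of the remaining cups. No cups are left after $O((n/\ell)^{3/2}\log n)$ steps.

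To implement this, sort the anchors around each point, in $O(n^2\log n)$ total time. The anchors that pin a given cup at a given corner $p$ are consecutive in the circular order around $p$. They thus form at most two intervals of the sorted list, which we find by binary search. Store the intervals at $p$ in a segment tree, augmented to maintain a position covered by the largest number of intervals. Keep these $n$ maxima in a priority queue. An insertion or deletion of an interval takes $O(\log n)$ time. The intervals containing a chosen anchor are listed in $O(\log n)$ time plus constant time for each. There are $O(M\ell)$ intervals, and each is inserted and deleted once. \npf

\section{Largest convex polygons and largest empty polygons}

An anchor $a=(p,H)$ {\em holds} a polygon $K$ if $p$ is a vertex of $K$ and all other vertices of $K$ lie in $H$. A polygon is contained in the cone spanned by the two edges at any of its vertices. Consequently, {\em an anchor that pins a chain of consecutive vertices of $K$ holds $K$}.

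A standard projective transformation turns the polygons held by $a$ into cups. Choose affine coordinates in which $p$ is the origin and $H=\{y>0\}$, and define
$$\pi(x,y)=(x/y,\,1/y),\qquad Q_a=\pi(P\cap H).$$
Lines through $p$ become vertical lines. The line $bx+cy=1$ becomes the line $Y=bX+c$, and its side containing $p$ becomes the upper side. Hence $Q_a$ is in general position and has distinct abscissas. Its left-to-right order is the angular order of $P\cap H$ around $p$.

\begin{lemma}\label{l-proj}
Let $v_1,\ldots,v_j\in P\cap H$ be listed in this order, with $j\ge2$. Then $p,v_1,\ldots,v_j$ are the consecutive vertices of a polygon if and only if $\pi(v_1),\ldots,\pi(v_j)$ is a cup. The polygon is empty if and only if all edges of the cup are clear in $Q_a$.
\end{lemma}
\begin{proof}
The closed path $p,v_1,\ldots,v_j$ is simple and bounds the union of the triangles $pv_iv_{i+1}$. Its interior angles at $p$, $v_1$ and $v_j$ are convex. For $1<i<j$, the angle at $v_i$ is convex if and only if $v_{i+1}$ and $p$ are on the same side of the line $v_{i-1}v_i$. This says that $\pi(v_{i+1})$ is above the line through $\pi(v_{i-1})$ and $\pi(v_i)$, and proves the first claim.

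By general position, the polygon is empty if and only if all the triangles $pv_iv_{i+1}$ are empty. A point $q$ is inside such a triangle if and only if it lies in $H$, is between $v_i$ and $v_{i+1}$ in angular order, and is on the same side of $v_iv_{i+1}$ as $p$. This says that $\pi(q)$ is vertically above the corresponding edge of the cup.
\end{proof}

We prove the two main theorems together. For Theorem \ref{t-convex}, call every polygon and every cup {\em feasible}. For Theorem \ref{t-empty}, call a polygon feasible if it is empty, and a cup in $Q_a$ feasible if all its edges are clear. By Lemma \ref{l-proj}, for $j\ge2$ the feasible polygons of size $j+1$ held by $a$ correspond to the feasible cups in $Q_a$ with $j$ vertices.

For $v\in Q_a$ and $j\ge2$, let $T_j[a,v]$ be the smallest slope of the last edge of a feasible cup in $Q_a$ that has $j$ vertices and ends at $v$. Put $T_j[a,v]=+\infty$ if there is no such cup, and put $T_1[a,v]=-\infty$. Then
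\begin{equation}\label{e-dp}
T_{j+1}[a,v]=\min\{\sigma(u,v)~:~u\in Q_a,\ x(u)<x(v),\ T_j[a,u]<\sigma(u,v)\},
\end{equation}
where, in the case of empty polygons, the minimum is restricted to clear segments $uv$. This is the minimum witness problem of Theorem \ref{t-dom}, with thresholds $T_j[a,\cdot]$. Storing the witnesses and following them backwards gives the next lemma.

\begin{lemma}\label{l-table}
Given an anchor $a$ and $\ell\ge2$, all entries $T_j[a,v]$ with $j\le\ell$ can be computed in $O(\ell n\log^3n)$ time. A cup attaining a finite entry $T_j[a,v]$ can then be listed in $O(j)$ time.
\end{lemma}

\noindent{\bf Proof of Theorems \ref{t-convex} and \ref{t-empty}:}\,
The algorithm maintains a length $\ell$ and a set $S$ of anchors. Initially $\ell=\ell_0=\max\{14,\lceil n^{1/3}\rceil\}$, and $S$ consists of the $n$ anchors $(p,\{x>x(p)\})$ with $p\in P$. It repeats the following stage.
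\begin{enumerate}
\item Compute $T_j[a,v]$ for all $a\in S$, $v\in Q_a$ and $j\le\ell$.
\item If all the entries $T_\ell[a,v]$ are $+\infty$, take a finite entry $T_j[a,v]$ with $j$ as large as possible. Output the corresponding polygon and stop.
\item Otherwise, for every finite entry $T_\ell[a,v]$, list a cup $C(a,v)$ attaining it. The preimages of these cups in $P$ form a multiset $\cal F$ of chains with $\ell$ vertices each. Replace $S$ by the set of anchors that Theorem \ref{t-hit} gives for $\cal F$, and then double $\ell$.
\end{enumerate}
Let $k$ be the largest size of a feasible polygon. Whenever step 3 is reached, there is a feasible polygon of size $\ell+1$, and so $\ell\le k-1<n$. Also $|{\cal F}|\le|S|n<2n^3$. Thus Theorem \ref{t-hit} applies, and the algorithm stops after $O(\log n)$ stages.

We claim that {\em at the start of every stage, some anchor of $S$ holds a feasible polygon of size $k$}. This is true initially, since every polygon is held by the initial anchor at its leftmost vertex. Suppose that it is true in a stage that reaches step 3. Let $a\in S$ hold a feasible polygon of size $k$, and let $v_1,\ldots,v_{k-1}$ be the corresponding cup in $Q_a$. As $\ell\le k-1$, its first $\ell$ vertices show that
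$$T_\ell[a,v_\ell]\le\sigma(v_{\ell-1},v_\ell).$$
So $C(a,v_\ell)$ exists. If $\ell<k-1$, its last slope is smaller than $\sigma(v_\ell,v_{\ell+1})$. Therefore $C(a,v_\ell)$ followed by $v_{\ell+1},\ldots,v_{k-1}$ is again a cup with $k-1$ vertices. It is feasible, since each of its edges belongs to a feasible cup. By Lemma \ref{l-proj} it corresponds to a feasible polygon $K'$ of size $k$. The preimage of $C(a,v_\ell)$ is a chain of consecutive vertices of $K'$, and it belongs to $\cal F$. One of the new anchors pins this chain, and hence holds $K'$. This proves the claim.

Consider the last stage. By the claim, for some $a\in S$ there is a feasible cup in $Q_a$ with $k-1$ vertices. We have $k-1<\ell$, since otherwise its first $\ell$ vertices would give a finite entry of $T_\ell$. Thus a finite entry of $T_{k-1}$ is computed, and the output is a feasible polygon of size $k$.

It remains to bound the running time. By Lemma \ref{l-table} and Theorem \ref{t-hit}, a stage takes
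$$O(|S|\,\ell\,n\log^3n+n^2\log n)$$
time. For the first stage this is $O(n^{7/3}\log^3n)$. In each later stage $|S|=O((n/\ell)^{3/2}\log n)$ and $\ell<2n$, so the stage takes $O(n^{5/2}\ell^{-1/2}\log^4n)$ time. Summing over $\ell=2\ell_0,4\ell_0,\ldots$ gives
$$O(n^{5/2}\ell_0^{-1/2}\log^4n)=O(n^{7/3}\log^4n).$$

Finally, in step 1 we stop applying (\ref{e-dp}) to an anchor as soon as all its entries for the current $j$ are $+\infty$. This happens by $j=k$. If $k\le\ell_0$, the first stage is also the last, and it takes $O(kn^2\log^3n)$ time. If $k>\ell_0$, then $\min\{k,n^{1/3}\}=n^{1/3}$. The stated bound holds in both cases. \npf

Running only step 1, with the initial anchors and $\ell=r-1$, decides in $O(rn^2\log^3n)$ time whether $P$ has an empty polygon of a given size $r$. For example, there are arbitrarily large sets with no empty heptagon \cite{Ho83}, and these sets can be recognized in $O(n^2\log^3n)$ time.

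\section{Concluding remarks and open problems}

We have shown that a largest convex polygon and a largest empty convex polygon can both be found in $O(n^{7/3}\log^4n)$ time. The bottleneck is at polygons with about $n^{1/3}$ vertices, and better hitting sets for arbitrary families of chains will not remove it. By a construction of Jarn\'{\i}k \cite{Ja26}, the $\sqrt n\times\sqrt n$ grid contains $\Omega(n)$ translates of a convex polygon with $\Omega(n^{1/3})$ vertices. After a small perturbation into general position, each anchor holds at most two of them, so $\Omega(n)$ anchors are needed to hold them all. Several questions remain.\\
(i) Can either problem be solved in $n^{2+o(1)}$ time?\\
(ii) The recurrence (\ref{e-dp}) keeps one slope for each point and each number of vertices. Can a comparable running time be achieved when the points carry real weights and a heaviest polygon is sought?\\
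(iii) The cubic algorithms of \cite{EG89} use linear space, whereas ours store the chains of $\cal F$ explicitly. Is truly sub-cubic time possible with near-linear space?

\begin{thebibliography}{99}

\bibitem{AZ} M. Aigner and G. M. Ziegler, {\em Proofs from THE BOOK}, Springer, 1998.

\bibitem{ACNS82} M. Ajtai, V. Chv\'atal, M. Newborn and E. Szemer\'edi, Crossing-free subgraphs, {\em Annals of Discrete Mathematics} 12 (1982), 9--12.

\bibitem{AV26} J. Alman and V. Vassilevska Williams, Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs, arXiv:2610.06783, 2026.

\bibitem{AR85} D. Avis and D. Rappaport, Computing the largest empty convex subset of a set of points, {\em Proc. 1st Symposium on Computational Geometry}, 1985.

\bibitem{CK80} V. Chv\'atal and G. Klincsek, Finding largest convex subsets, {\em Congressus Numerantium} 29 (1980), 453--460.

\bibitem{De98} T. K. Dey, Improved bounds for planar $k$-sets and related problems, {\em Discrete \& Computational Geometry} 19 (1998), 373--382.

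\bibitem{DEO90} D. P. Dobkin, H. Edelsbrunner and M. H. Overmars, Searching for empty convex polygons, {\em Algorithmica} 5 (1990), 561--571.

\bibitem{DP09} R. Duan and S. Pettie, Fast algorithms for (max,min)-matrix multiplication and bottleneck shortest paths, {\em Proc. 20th SODA}, 2009.

\bibitem{EG89} H. Edelsbrunner and L. J. Guibas, Topologically sweeping an arrangement, {\em Journal of Computer and System Sciences} 38 (1989), 165--194.

\bibitem{ES35} P. Erd\H{o}s and G. Szekeres, A combinatorial problem in geometry, {\em Compositio Mathematica} 2 (1935), 463--470.

\bibitem{Ho83} J. D. Horton, Sets with no empty convex 7-gons, {\em Canadian Mathematical Bulletin} 26 (1983), 482--484.

\bibitem{Ja26} V. Jarn\'{\i}k, \"Uber die Gitterpunkte auf konvexen Kurven, {\em Mathematische Zeitschrift} 24 (1926), 500--518.

\bibitem{Ki99} V. King, Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs, {\em Proc. 40th FOCS}, 1999.

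\bibitem{KW11} C. Knauer and D. Werner, Erd\H{o}s--Szekeres and testing weak $\varepsilon$-nets are NP-hard in 3 dimensions -- and what now?, arXiv:1111.5979, 2011.

\bibitem{Le83} F. T. Leighton, {\em Complexity Issues in VLSI}, MIT Press, 1983.

\bibitem{Ma91} J. Matou\v{s}ek, Computing dominances in $E^n$, {\em Information Processing Letters} 38 (1991), 277--278.

\bibitem{Pr79} F. P. Preparata, An optimal real-time algorithm for planar convex hulls, {\em Communications of the ACM} 22 (1979), 402--405.

\bibitem{Sz97} L. A. Sz\'ekely, Crossing numbers and hard Erd\H{o}s problems in discrete geometry, {\em Combinatorics, Probability and Computing} 6 (1997), 353--358.

\bibitem{Va08} V. Vassilevska, Nondecreasing paths in a weighted graph or: how to optimally read a train schedule, {\em Proc. 19th SODA}, 2008.

\bibitem{VWY06} V. Vassilevska, R. Williams and R. Yuster, Finding heaviest $H$-subgraphs in real weighted graphs, with applications, arXiv preprint, September 2006.

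\bibitem{Zw02} U. Zwick, All pairs shortest paths using bridging sets and rectangular matrix multiplication, {\em Journal of the ACM} 49 (2002), 289--317.

\end{thebibliography}

\end{document}
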